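# An explicit bound for the walls of the Kähler cone of every compact hyperkähler manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mongardi and Onorati classified the walls of the Kähler cone of manifolds of OG10 type. We give an explicit bound for the squares of wall classes on an arbitrary compact hyperkähler manifold, in terms of the dimension, the Fujiki constant and the Beauville–Bogomolov–Fujiki lattice. For the numerical invariants of OG10 the bound yields exactly their list. It also makes the Amerik–Verbitsky boundedness theorem effective and removes its hypothesis $b_2\ge5$.

## 1. Introduction

Let $X$ be a compact hyperkähler (irreducible holomorphic symplectic) manifold of dimension $2n$. Let $q$ be the Beauville–Bogomolov–Fujiki form on $\Lambda=H^2(X,\mathbb Z)$. Put $b=b_2(X)$ and $\Delta=|\det\Lambda|$. Normalise the Fujiki constant by
$$\int_X\alpha^{2n}=c_X\,(2n-1)!!\,q(\alpha)^n ,$$
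and use the convention $(-1)!!=1$. We identify $H_2(X,\mathbb Z)/\text{torsion}$ with $\Lambda^\vee\subset\Lambda_{\mathbb Q}$, and write $U$ for the hyperbolic plane.

A *wall class* is a primitive $R\in\Lambda^\vee$ of type $(1,1)$, with $q(R)<0$, such that for some Hodge monodromy operator $\gamma$ the hyperplane $\gamma(R)^\perp$ supports a codimension-one face of the Kähler cone of a birational model of $X$. These are the primitive MBM homology classes of [AV15]. Equivalently, $R=z/\operatorname{div}(z)$ for a wall divisor $z$ in the sense of [Mo].

We use two theorems of [AV15]. A wall class remains one under deformations along which it stays of type $(1,1)$. The Kähler cone is a connected component of the complement of the hyperplanes $R^\perp$ in the positive cone $\mathcal C_X$, where $R$ runs over the wall classes.

### Previous results

Mongardi and Onorati [MO] proved that the wall divisors on a manifold of OG10 type are exactly the primitive $(1,1)$-classes $z$ with
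$$(q(z),\operatorname{div}z)\in\{(-2,1),\ (-4,1),\ (-6,3),\ (-24,3)\}.\tag{1}$$
Walls are also classified for $K3^{[n]}$ type [BM, BHT, Mo], where the optimal bound is $q(R)\ge-(n+3)/2$, for generalised Kummer type [Y], and for OG6 type [MR]. All these classifications rest on moduli spaces of sheaves on surfaces.

For an arbitrary deformation type, Hassett and Tschinkel [HT] predicted a lower bound for the squares of extremal rays. Explicit bounds are known for divisorial contractions [HT, Ma].

Amerik and Verbitsky conjectured that wall classes have bounded square in each deformation class [AV15, Conjecture 6.4]. They proved this for $b\ge5$ [AV20, Theorem 3.17] by a limit argument in homogeneous dynamics, which gives no value for the bound. By the recent finiteness theorem for deformation classes with $b\ge5$ ([EFGMS] combined with [EM] or [OAI]), their bound depends only on $n$, but it is still not explicit. To my knowledge, no explicit bound for flopping walls was known beyond the known deformation types.

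### New results

Put $a=b+2n-1$. For $1\le k\le n$ define
$$B_k=\Bigg(\prod_{j=0}^{k-1}(j+2)\,\frac{a-j}{a-2j}\Bigg)^{1/k}.$$
The factors increase with $j$, so $2=B_1\le\dots\le B_n$. Since $a\ge2k+2$, we have $\frac{a-j}{a-2j}\le\frac{k+1}{k+1-j}$, and hence $B_k\le k+1$.

An *elementary contraction* is a birational morphism of relative Picard number one onto a normal projective variety.

**Theorem 1.** Let $X$ be projective and let $f\colon X\to Y$ be an elementary contraction. Let $R\in\Lambda^\vee$ be the primitive generator of the contracted ray. Write $\operatorname{codim}\operatorname{Sing}Y=2k$ and $m=n-k$.

1. One always has
$$|q(R)|\le B_k\Big(c_X\,(2m-1)!!\,\big(2\Delta^{1/(b-2)}\big)^{m}\Big)^{1/k}.$$
2. If $\Lambda$ contains $U^{\oplus2}$, then
$$|q(R)|\le B_k\,c_X^{1/k}.$$

All known examples satisfy the hypothesis of part 2. Let $\beta_k$ be the bound in part 2 when it applies, and the bound in part 1 otherwise. Put
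$$\beta=\max\{\min(4,\beta_1),\ \beta_2,\dots,\beta_n\}.$$

**Theorem 2.** Let $X$ be any compact hyperkähler manifold, projective or not, with any second Betti number. Every wall class satisfies $q(R)\ge-\beta$.

If $\Lambda\supset U^{\oplus2}$, then $\beta\le(n+1)\sqrt{c_X}$. If moreover $c_X=1$, then $\beta=B_n$.

Since $\operatorname{div}(z)$ divides $\Delta$, every wall divisor satisfies $|q(z)|\le\Delta^2\beta$. This proves the Amerik–Verbitsky conjecture with an explicit constant, including the remaining case $b=4$ (in which no example is known).

The bound is attained in each of the following cases, all of which have $c_X=1$.

| Type | $n$ | $b$ | $B_n^{\,n}$ | $\beta$ |
|---|---|---|---|---|
| K3 | 1 | 22 | 2 | 2 |
| $K3^{[2]}$ | 2 | 23 | 25/4 | 5/2 |
| $K3^{[3]}$ | 3 | 23 | 27 | 3 |
| OG10 | 5 | 24 | 1024 | 4 |

**Corollary 3.** Let $X$ be any hyperkähler tenfold with the same lattice and Fujiki constant as OG10. Then every wall divisor of $X$ belongs to the list (1).

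Thus the exclusion of all other classes in [MO] is one numerical case of Theorem 2. That the four classes do occur on OG10 is shown by the examples of [MO], which I do not reprove. In general Theorem 2 is only a necessary condition for being a wall class, and its constant is not optimal for every deformation type.

**Corollary 4.** Let $X$ be any compact hyperkähler manifold and let $\alpha\in\mathcal C_X$. Then $\alpha$ is Kähler in each of the following cases.

1. There is a Kähler class $\kappa$ such that $q(\alpha,R)>0$ for all $R\in\Lambda^\vee$ of type $(1,1)$ with $-\beta\le q(R)<0$ and $q(\kappa,R)>0$.
2. There is an ample $H\in\Lambda$ with $q(\alpha,H)^2<q(\alpha)\big(q(H)+1/\beta\big)$.

### Method

We attach to a wall an intersection number on the graph of its flop. The Hodge–Riemann relations bound this number above by a multiple of $|q(R)|^{-k}$. Integrality bounds it below. No description of the exceptional locus is needed.

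Some ingredients have precedents. Hassett and Tschinkel, also with Harvey [HHT], computed squares of lines from the cohomology classes of Lagrangian projective spaces. Sawon [Saw] and Beckmann–Song [BS] applied the Hodge–Riemann relations to the part of $c_2$ orthogonal to the Verbitsky component. Integrality of Riemann–Roch polynomials is used to constrain Fujiki constants in [DHMV]. The main new step is the primitive class $\rho$ constructed in §4.

## 2. The two sides of a wall

In §§2–5, $f\colon X\to Y$ is as in Theorem 1. Cohomology has rational coefficients unless stated otherwise.

The variety $Y$ has symplectic, hence rational, singularities. By Kaledin [K], $f$ is semismall and $\operatorname{Sing}Y$ has even codimension $2k$. Being crepant, $f$ is an isomorphism exactly over $Y_{\rm reg}$. If $k\ge2$, then $f$ is small, by semismallness. If $k=1$, then $f$ is divisorial, since otherwise $Y$ would be terminal and hence smooth in codimension two.

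Put $V=\Lambda_{\mathbb Q}$ and $N=R^\perp\subset\Lambda$. Pullback identifies $H^2(Y)$ with $N_{\mathbb Q}$ [BL, Lemma 2.1]. Fix a very ample class $\omega$ on $Y$. Since $q(\omega)>0$, we have $q(R)<0$. Thus $N$ has signature $(3,b-4)$. Set
$$\delta=1/|q(R)|,\qquad D=R/q(R).$$
Then $q(D,R)=1$, $q(D)=-\delta$ and $V=\mathbb QD\oplus N_{\mathbb Q}$. The class $D$ is $f$-ample.

We define $f^+\colon X^+\to Y$ and an isometry $\phi\colon\Lambda\to H^2(X^+,\mathbb Z)$ as follows.

*Small case.* Let $f^+$ be the flop of $f$, which exists by [BCHM]. By [N3], $X^+$ is smooth, so it is hyperkähler. Let $\phi$ be the Hodge isometry induced by the birational map [H].

*Divisorial case.* The exceptional locus is a prime divisor $E_0$ with $E_0\cdot R<0$. For $\nu\in N$ we have $\int_X E_0\nu^{2n-1}=0$. The Fujiki relation gives $E_0\perp N$, so $D$ is a negative multiple of $E_0$. Put $X^+=X$ and $f^+=f$. Let $\phi(x)=x-2q(x,R)D$ be the reflection in $E_0$, which is integral by Markman [Ma]. In particular $2D\in\Lambda$, so $4/q(R)=q(2D)$ is a nonzero integer. Hence
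$$|q(R)|\le4\qquad\text{if }k=1.\tag{2}$$

In both cases $\phi\circ f^*=(f^+)^*$. The class $D_+=\phi(D)$ is $f^+$-anti-ample. The classes $D$ and $D_+$ are represented by $\mathbb Q$-divisors with the same pushforward to $Y$. Comparing the degrees $\omega^{2n}$ gives $c_{X^+}=c_X$.

Let $\Gamma$ be the normalisation of the component of $X\times_YX^+$ that dominates $Y$. Let $g\colon\Gamma\to Y$ be the projection, and let $G\to\Gamma$ be a projective resolution. We omit pullbacks from the notation. On $\Gamma$ put
$$\eta=D-D_+,\qquad E=-\eta .$$
The class $\eta$ is $g$-ample, and $E$ is represented by a $g$-exceptional $\mathbb Q$-Cartier divisor. By the negativity lemma [KM, Lemma 3.39],
$$E\ge0,\qquad \operatorname{Supp}E=g^{-1}(\operatorname{Sing}Y).\tag{3}$$

For $u\in\operatorname{Sym}^\bullet V$, we write $u$ for its image in $H^*(X)$ and $u_+$ for its image in $H^*(X^+)$ under $\phi$. On $G$ we have $\nu_+=\nu$ for all $\nu\in N_{\mathbb Q}$. Therefore
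$$u-u_+\ \text{ is divisible by }\eta\text{ in }H^*(G).\tag{4}$$

The quantity we will estimate is
$$F(\alpha)=\int_G E\,D^k(-D_+)^{k-1}\alpha^{2m},\qquad\alpha\in N_{\mathbb Q}.$$
It does not depend on the resolution $G$.

## 3. Two relations in the Verbitsky component

Put $Q_j=(q/2)^j/j!$, a polynomial function on $V$. An element $u\in\operatorname{Sym}^jV$ acts on such functions as a constant-coefficient differential operator $u(\partial)$. Differentiating the Fujiki relation gives
$$\int_X u\,\frac{\alpha^{2n-j}}{(2n-j)!}=c_X\,\big(u(\partial)Q_n\big)(\alpha).\tag{5}$$

By Verbitsky's theorem [V], the subalgebra $SH^*\subset H^*(X)$ generated by $V$ satisfies Poincaré duality. So $u=0$ in $H^*(X)$ if and only if $u(\partial)Q_n=0$. In particular, $u=0$ implies $u_+=0$.

Hard Lefschetz holds on $SH^*$ for a Kähler class, by injectivity and equality of dimensions. The relations in $SH^*$ are $O(V_{\mathbb C})$-invariant, so it holds for every class of nonzero square, and in particular for $\omega$.

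Let $\theta\in\operatorname{Sym}^2N_{\mathbb Q}$ be the tensor dual to $q|_N$. It has Hodge type $(2,2)$.

**Lemma 5.** There are homogeneous elements $p=D^k+w$, with $w\in\theta\,\mathbb Q[D,\theta]$, and $y\in\operatorname{Sym}^{k-1}V$ such that
$$\omega^{2m+1}p=0,\qquad \omega^{2m}\big(D^{k+1}-\omega^2y\big)=0\qquad\text{in }H^*(X),\tag{6}$$
and
$$(-1)^k(k+1)\int_Xp^2\omega^{2m}=B_k^k\,\delta^k\,c_X\,(2m-1)!!\,q(\omega)^m.\tag{7}$$

*Proof.* The element $y$ exists because $\omega^{2m+2}\colon SH^{2(k-1)}\to SH^{2(2n-k+1)}$ is bijective.

Write $\alpha=xD+\nu$ with $\nu\in N_{\mathbb Q}$, so that $q(\alpha)=-\delta x^2+q(\nu)$. Then $D(\partial)=\partial_x$, and $\theta(\partial)$ is the Laplacian in the $b-1$ coordinates of $\nu$. Put $u_j=x^jQ_{n-j}$. We have $\partial_xu_0=-\delta u_1$. For $1\le j\le n-1$, direct differentiation gives
$$\partial_xu_j=jx^{j-1}Q_{n-j}-\delta u_{j+1},$$
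$$\theta(\partial)u_{j-1}=(a-2j)x^{j-1}Q_{n-j}+\delta u_{j+1}.$$
Hence
$$\partial_xu_j-\frac{j}{a-2j}\,\theta(\partial)u_{j-1}=-\delta\,\frac{a-j}{a-2j}\,u_{j+1}.$$

Put $\mu_j=(-\delta)^j\prod_{i=0}^{j-1}\frac{a-i}{a-2i}$, and define
$$p_0=1,\qquad p_1=D,\qquad p_{j+1}=Dp_j-\frac{j\,\mu_j}{(a-2j)\,\mu_{j-1}}\,\theta\,p_{j-1}.$$
By induction, $p_j(\partial)Q_n=\mu_ju_j$. Take $p=p_k$. Since $\partial_\omega x=0$,
$$(\omega^{2m}p)(\partial)Q_n=\mu_k\,(2m-1)!!\,q(\omega)^m\,x^k .$$
Applying $\partial_\omega$ once more gives zero, which proves the first relation in (6). Applying $p(\partial)$ instead, and using $p(\partial)x^k=k!$ and (5), gives (7). ∎

## 4. The Hodge–Riemann inequality

**Lemma 6.** Let $Z$ be an irreducible projective variety of dimension $2k$, let $r\colon\widetilde Z\to Z$ be a projective resolution, and let $A$ be an ample rational class on $Z$. Suppose that $\rho\in H^{2k}(Z)$, that $r^*\rho$ has type $(k,k)$, and that $r^*(A\rho)=0$. Then
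$$(-1)^k\int_{\widetilde Z}r^*\rho^2\ge0 .$$

*Proof.* The intersection cohomology $IH^j(Z)$ is pure of weight $j$ and satisfies the Hodge–Riemann relations for $A$. The natural map $\iota\colon H^*(Z)\to IH^*(Z)$ is a morphism of mixed Hodge structures, compatible with multiplication by $A$ and with the intersection pairings. For these facts see [Sa1, Sa2] and [dCM, Theorem 2.2.3].

The kernel of $r^*$ on $H^j(Z)$ is $W_{j-1}$ [De, Proposition 8.2.5]. So $\iota$ factors through a morphism of pure Hodge structures $\operatorname{im}(r^*)\to IH^*(Z)$. Thus $\iota(\rho)$ is a real primitive class of type $(k,k)$ in the middle degree. Its square is $\int_{\widetilde Z} r^*\rho^2$, and the Hodge–Riemann relations give the claim. ∎

**Proposition 7.** One has
$$0<F(\omega)\le B_k^k\,\delta^k\,c_X\,(2m-1)!!\,q(\omega)^m .$$

*Proof.* **Step 1: slicing.** Let $S\subset Y$ be the intersection of $2m$ general members of $|\omega|$, with $S=Y$ if $m=0$. Let $M$, $M^+$, $\Gamma_S$ and $G_S$ be its preimages in $X$, $X^+$, $\Gamma$ and $G$. By Bertini's theorems they are irreducible of dimension $2k$ and birational to $S$, and $M$, $M^+$, $G_S$ are smooth.

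The set $S\cap\operatorname{Sing}Y$ is finite and nonempty. By (3), $E|_{\Gamma_S}$ is a nonzero effective divisor lying over this set. Classes in $H^2(Y)$ restrict to zero on its support, and $\eta$ is ample there. Therefore
$$\eta\,\nu=0\ \text{ in }H^*(G_S)\text{ for all }\nu\in N_{\mathbb Q},\qquad\qquad\int_{G_S}E\,\eta^{2k-1}>0.\tag{8}$$
In particular $\eta\omega=0$ and $\eta w=0$ on $G_S$.

**Step 2: relations on the slice.** We claim that the Gysin map $H^{2k+2}(M)\to H^{2n+2m+2}(X)$ is injective. This is trivial if $m=0$.

Suppose $m>0$. Since $f$ is semismall, $Rf_*\mathbb Q[2n]$ is perverse. The set $Y\setminus S$ is a union of $2m$ affine open sets. Artin vanishing and Mayer–Vietoris give $H^i(X\setminus M)=0$ for $i\ge2n+2m$. The kernel of the Gysin map is a quotient of $H^{2n+2m+1}(X\setminus M)$, which proves the claim.

The same argument applies to $M^+$. Restriction followed by the Gysin map is multiplication by $\omega^{2m}$. Thus (6) and its counterpart on $X^+$ give
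$$\omega p=0,\qquad D^{k+1}=\omega^2y,\qquad D_+^{k+1}=\omega^2y_+\qquad\text{in }H^*(G_S).$$
Combining these with (4) and (8), we obtain
$$\omega p=0,\qquad D^{k+1}=D_+^{k+1},\qquad \eta D^{k+1}=\eta D_+^{k+1}=0\qquad\text{in }H^*(G_S).\tag{9}$$

**Step 3: a primitive class.** In $H^{2k}(\Gamma_S)$ put
$$s=\frac1{k+1}\sum_{i=0}^kD^{k-i}D_+^i,\qquad\rho=s+w .$$
The pullback of $\rho$ to $G_S$ has type $(k,k)$. The difference $\rho-p=s-D^k$ is divisible by $\eta$. By (8) and (9), on $G_S$ we have
$$\omega\rho=\omega p=0,\qquad\eta\rho=\eta s=\frac{D^{k+1}-D_+^{k+1}}{k+1}=0 .$$
For small rational $t>0$ the class $\omega+t\eta$ is ample on $\Gamma_S$. Lemma 6 gives
$$(-1)^k\int_{G_S}\rho^2\ge0.\tag{10}$$

**Step 4: its square.** Put $I_j=\int_{G_S}D^{2k-j}D_+^j$ and
$$\varepsilon=\int_{G_S}E\,D^k(-D_+)^{k-1}=F(\omega),\qquad\varepsilon_+=\int_{G_S}E\,D^{k-1}(-D_+)^k .$$
We have $I_j-I_{j+1}=\int_{G_S}\eta\,D^{2k-1-j}D_+^j$. By (9), this vanishes unless $j=k-1$ or $j=k$. In those two cases,
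$$I_{k-1}-I_k=(-1)^k\varepsilon,\qquad I_k-I_{k+1}=-(-1)^k\varepsilon_+ .$$
The Fujiki relations on $X$ and $X^+$ give $I_0=I_{2k}$. It follows that
$$\varepsilon=\varepsilon_+,\qquad I_j=I_0\ \ (j\ne k),\qquad I_k=I_0-(-1)^k\varepsilon .$$

Expanding $\eta^{2k-1}$ and using (8) and (9), we find
$$0<\int_{G_S}E\,\eta^{2k-1}=\binom{2k-1}{k}(\varepsilon+\varepsilon_+).$$
So $\varepsilon>0$.

Since $\eta w=0$, we have $\rho^2-p^2=s^2-D^{2k}$. Exactly $k+1$ of the $(k+1)^2$ terms of $s^2$ involve the monomial $D^kD_+^k$. Hence
$$\int_{G_S}\rho^2=\int_Xp^2\omega^{2m}-\frac{(-1)^k\varepsilon}{k+1}.$$
Now (10) and (7) give the upper bound for $\varepsilon$. ∎

## 5. Integrality

We first deform the contraction so that Fujiki's argument [F] applies on $G$.

**Lemma 8.** After replacing $f$ by an elementary contraction of a projective deformation of $X$, with the same $R$ and $k$, one can choose $G$ with the following property. If $\gamma\in H^{4n-2r}(G)$ is a polynomial in $D$, $D_+$ and the Chern classes of $G$, then the function
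$$\alpha\longmapsto\int_G\gamma\,\alpha^r,\qquad\alpha\in N_{\mathbb Q},$$
is zero for odd $r$, and is a constant multiple of $q(\alpha)^{r/2}$ for even $r$.

*Proof.* Let $\mathcal Y\to T$ be the universal locally trivial deformation of $Y$. By [BL, Theorem 1.1], $T$ is identified with the locus in $\operatorname{Def}(X)$ where $R$ stays of type $(1,1)$, and $f$ extends to a morphism $\mathcal X\to\mathcal Y$ over $T$. Likewise $f^+$ extends to $\mathcal X^+\to\mathcal Y$. In the divisorial case take $\mathcal X^+=\mathcal X$. By local Torelli, the periods $[\sigma_t]$ fill an open subset of the quadric $\{q=0\}\subset\mathbb P(N_{\mathbb C})$.

Shrink $T$ to a small ball. Then the following hold.

- The maps $f_t$ and $f_t^+$ are bimeromorphic. By local triviality, $Y_t$ has rational singularities and $\operatorname{Sing}Y_t$ has codimension $2k$.
- Every class in $H^2(Y)$ extends to $\mathcal Y$. So all curves contracted by $f_t$ have class in $\mathbb QR$.
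- Multiples of $D$ and $-D_+$ extend to line bundles on $\mathcal X$ and $\mathcal X^+$ that are ample over $\mathcal Y$.
- If $k\ge2$, then $\mathcal X\dashrightarrow\mathcal X^+$ is an isomorphism outside subsets of fibrewise codimension at least two. So it induces $\phi$ on the second cohomology of every fibre.
- Each $Y_t$ is Kähler, as a small deformation of a compact Kähler variety with rational singularities [N1].

Since $N$ has signature $(3,b-4)$, the periods orthogonal to some positive class of $N$ are dense in $T$. At these points $X_t$ is projective [H]. Then $Y_t$ is Moishezon and Kähler with rational singularities, so it is projective [N2]. For such $t$, the map $f_t$ is an elementary contraction with the same $R$ and $k$, and $(f_t^+,\phi)$ is the pair attached to it in §2.

Let $\mathcal G$ be a resolution of the main component of $\mathcal X\times_{\mathcal Y}\mathcal X^+$, by a projective morphism that is an isomorphism over $\mathcal Y_{\rm reg}$. By generic smoothness there is a ball $T'\subset T$, not necessarily containing the origin, over which $\mathcal G$ is a smooth proper family with fibres bimeromorphic to the $X_t$. Choose $t_0\in T'$ with $X_{t_0}$ projective. Replace $f$ by $f_{t_0}$ and take $G=\mathcal G_{t_0}$.

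On every fibre over $T'$, the class $\gamma$ is represented by a closed form of type $(2n-r,2n-r)$, and $\sigma_t$ by a closed $(2,0)$-form. So $\gamma\sigma_t^i=0$ whenever $2i>r$. It follows that the degree $r$ polynomial $\alpha\mapsto\int_G\gamma\alpha^r$ on $N_{\mathbb C}$ vanishes to order at least $\lceil r/2\rceil$ at each $\sigma_t$.

The form $q|_N$ has rank at least three, so it is irreducible. Hence $q^{\lceil r/2\rceil}$ divides this polynomial, and comparing degrees finishes the proof. ∎

The replacement does not change the statement of Theorem 1, so we make it from now on. By Lemma 8,
$$F(\alpha)=c_f\,(2m-1)!!\,q(\alpha)^m$$
for a rational constant $c_f$. Proposition 7 becomes
$$c_f>0,\qquad c_f\,|q(R)|^k\le B_k^k\,c_X.\tag{11}$$

**Lemma 9.**

1. One has $c_f\,(2m-1)!!\,\big(2\Delta^{1/(b-2)}\big)^m\ge1$.
2. If $\Lambda\supset U^{\oplus2}$, then $c_f$ and $c_X$ are positive integers.

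*Proof.* Since $R$ is primitive, there is $\lambda\in\Lambda$ with $q(\lambda,R)=1$. Write $\lambda=D+\nu$ with $\nu\in N_{\mathbb Q}$. Then $\lambda_+=D_++\nu$ is also integral, and $E=\lambda_+-\lambda$ on $G$.

A product of $2m+1$ classes in $H^2(Y)$ vanishes on $\operatorname{Sing}Y$, which has dimension $2m$. By (3), its product with $E$ is zero. Therefore
$$F(\alpha)=\int_G(\lambda_+-\lambda)\,\lambda^k(-\lambda_+)^{k-1}\alpha^{2m}.\tag{12}$$

*Part 1.* By (12), $F$ takes integer values on $N$. Let $d$ be the greatest common divisor of the values of $q$ on $N$. Then $c_f(2m-1)!!\,d^m$ is a positive integer.

Let $d_0$ be the greatest common divisor of the numbers $q(x,x')$ with $x,x'\in N$. Then $d\mid2d_0$. A basis of $N$ together with $\lambda$ is a basis of $\Lambda$. In the expansion of its Gram determinant, each term contains at least $b-2$ entries of the $N\times N$ block. So $d_0^{\,b-2}\mid\Delta$, which gives $d\le2\Delta^{1/(b-2)}$.

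*Part 2.* Write $\Lambda=U^{\oplus2}\oplus\Lambda_0$, and identify $U^{\oplus2}$ with $(M_2(\mathbb Z),2\det)$. By Smith normal form, an element of $SL_2(\mathbb Z)\times SL_2(\mathbb Z)$ makes the component of $R$ in this summand diagonal. The antidiagonal matrices then form a copy of $U$ orthogonal to $R$.

Thus $\Lambda=U\oplus\Lambda'$ with $U\subset N$. Choose $\lambda\in\Lambda'$. Then $\nu\perp U$. Put
$$\xi=(e^{\lambda_+}-e^{\lambda})(e^\lambda-1)^k(1-e^{\lambda_+})^{k-1},\qquad \Phi(\alpha)=\int_Ge^\alpha\,\xi\,\operatorname{td}(G)\quad(\alpha\in U).$$
The function $\Phi$ is an integer linear combination of the functions
$$\int_Ge^{\alpha+i\lambda+j\lambda_+}\operatorname{td}(G)=\int_Ge^{\alpha+(i+j)\nu}\,e^{iD+jD_+}\operatorname{td}(G).$$

The left side is an integer: by the Atiyah–Singer theorem, it is the index of the spin$^c$ Dirac operator twisted by a smooth complex line bundle. By Lemma 8, the right side is a polynomial in
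$$q(\alpha+(i+j)\nu)=q(\alpha)+(i+j)^2q(\nu).$$
Hence $\Phi(\alpha)=P(q(\alpha)/2)$ for a polynomial $P$. Since $q/2$ takes every integer value on $U$, we have $P(\mathbb Z)\subset\mathbb Z$.

The lowest-degree term of $\xi$ is $(\lambda_+-\lambda)\lambda^k(-\lambda_+)^{k-1}$. By (12), the top-degree part of $\Phi$ is $F(\alpha)/(2m)!$. So $P$ has leading term $c_f\,t^m/m!$. Its $m$-th finite difference is $c_f$, which is therefore an integer.

The same argument applies to $\int_Xe^\alpha\operatorname{td}(X)$. This is a polynomial in $t=q(\alpha)/2$ with leading term $c_Xt^n/n!$ [F, H], so $c_X\in\mathbb Z$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Combine (11) with Lemma 9. ∎

**Proof of Theorem 2.** Let $R$ be a wall class. Choose a positive rational class $h\perp R$ such that $h$ and $R$ are both of type $(1,1)$ on some small deformation of $X$. A very general such deformation is projective of Picard number two, and $R$ is still a wall class on it.

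Apply a Hodge monodromy operator and pass to a birational model. These operations preserve $q(R)$, the primitivity of $R$, the lattice and $c_X$. So we may assume that $X$ is projective of Picard number two and that $R^\perp$ supports a codimension-one face of its Kähler cone.

This face contains a class $\alpha$ with $q(\alpha)>0$. Let $\alpha_0$ be its orthogonal projection to $\operatorname{NS}(X)_{\mathbb R}$. It has the same degree as $\alpha$ on every curve, so it is nef. Also $q(\alpha_0)\ge q(\alpha)>0$ and $\alpha_0\perp R$. As the Picard number is two, $\alpha_0$ is a positive multiple of an integral class $L$.

The class $L$ is nef and big. It is not ample, because $R^\perp$ does not meet the Kähler cone. By the base point free theorem, $L$ defines an elementary contraction whose ray is generated by $\pm R$. Theorem 1 and (2) give $|q(R)|\le\beta$.

Now suppose that $\Lambda\supset U^{\oplus2}$. The last paragraph of the proof of Lemma 9 shows that $c_X\ge1$. For $k\ge2$ we get
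$$\beta_k\le(k+1)\,c_X^{1/k}\le(n+1)\sqrt{c_X}.$$
If $n\ge2$, then $\min(4,\beta_1)=\min(4,2c_X)\le\sqrt{8c_X}\le(n+1)\sqrt{c_X}$. If $n=1$, then $c_X=1$ and $\beta=2$. Finally, if $c_X=1$, then $\beta=\max_kB_k=B_n$. ∎

**Proof of Corollary 3.** By Rapagnetta [R], $\Lambda=U^{\oplus3}\oplus E_8(-1)^{\oplus2}\oplus A_2(-1)$ and $c_X=1$. Thus $a=33$ and
$$B_5^5=720\cdot\frac{32\cdot31\cdot30\cdot29}{31\cdot29\cdot27\cdot25}=1024=4^5 .$$
By Theorem 2, every wall divisor satisfies $-4\le q(z)/\operatorname{div}(z)^2<0$.

A primitive $z\in\Lambda$ has divisibility $1$ or $3$. In the first case $q(z)$ is even, so it is $-2$ or $-4$. In the second case the discriminant form of $A_2(-1)$ gives $q(z)\equiv-6\pmod{18}$. Since $q(z)\ge-36$, it is $-6$ or $-24$. ∎

**Proof of Corollary 4.** In case 1, Theorem 2 shows that $\alpha$ and $\kappa$ lie strictly on the same side of every wall. So $\alpha$ is Kähler.

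In case 2, work in the hyperbolic space $\mathbb P(\mathcal C_X)$. For a wall class $R$, the number $q(H,R)$ is a nonzero integer. Hence
$$\sinh^2\operatorname{dist}(H,R^\perp)=\frac{q(H,R)^2}{q(H)\,|q(R)|}\ge\frac1{\beta\,q(H)}>\frac{q(\alpha,H)^2}{q(\alpha)\,q(H)}-1=\sinh^2\operatorname{dist}(H,\alpha).$$
The segment from $H$ to $\alpha$ therefore meets no wall, and $\alpha$ is Kähler. ∎
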